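\documentclass{amsart}

\usepackage{amssymb}
\usepackage{paralist}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Torus degenerations of klt singularities]{Torus degenerations of\\klt singularities with finite symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}


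\begin{abstract}
We prove that a finite group acting on a klt singularity has a subgroup, of index bounded in terms of the dimension, that lies in the torus of an equivariant degeneration to a multigraded klt singularity.
The main step is a uniform bound for the torsion in the orbifold class groups of weakly exceptional log Fano pairs.

Consequently, a klt singularity whose regional fundamental group contains $(\ZZ/m)^s$ with $m$ large degenerates, after a cover of bounded degree, to one with an $s$-dimensional torus action.
This settles a problem left open by Moraga, who treated the case of full rank \cite{Mor20} and that of rank two on threefolds \cite{Mor21a}.
\end{abstract}

\subjclass[2020]{14B05, 14E30, 14J45, 14L30}

\keywords{klt singularity, torus action, Koll\'ar component, weakly exceptional Fano variety}

\maketitle

Let $(X,x)$ be a complex algebraic klt singularity of dimension $n$ with local ring $\OO$.
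We normalize divisorial valuations to have value group $\ZZ$, identify them with prime divisors on birational models, and write $a_X(v)$ for the log discrepancy of $v$.
A Koll\'ar component of $(X,x)$ is the exceptional divisor $E$ of a projective birational morphism $X'\to X$ such that $E$ is prime and lies over $x$, the pair $(X',E)$ is plt, and $-E$ is relatively ample.
For $v=\ord_E$ the ring $\gr_v\OO$ is finitely generated.
Its spectrum is klt, and it is the special fibre of a flat family over the affine line whose other fibres are an affine neighbourhood of $x$ \cite[\S2.4]{LX20}.

This construction can be iterated.
Put $X_0=X$ and $T_0=1$.
Let $v_i$ be a $T_{i-1}$-invariant Koll\'ar component over the distinguished point of $X_{i-1}$ which is non-trivial on the field of $T_{i-1}$-invariant rational functions.
Let $X_i$ be the spectrum of the associated graded ring, with the vertex as distinguished point.
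The degrees of this ring generate a lattice of rank $i$, so a torus $T_i$ of dimension $i$ acts faithfully on $X_i$.
The grading inherited from $v_1$ is positive.
We call $X_r$ a \emph{degeneration of rank $r$}; clearly $r\le n$.

If a finite group $G$ acts faithfully on $(X,x)$ and fixes all $v_i$, the degeneration is called $G$-equivariant.
Then $G$ acts on $X_r$ and commutes with $T_r$.
This action is faithful, since an element acting trivially on $\gr_v\OO$ acts unipotently, hence trivially, on $\OO$ modulo each valuation ideal.
A $G$-equivariant degeneration is \emph{maximal} if it cannot be prolonged by a further $G$-equivariant step.

The regional fundamental group of $(X,x)$ is finite \cite{Bra21}.
It has, like any finite group acting faithfully on $(X,x)$, an abelian subgroup with $n$ generators and of index at most a constant $J(n)$; see \cite{BFMS22} and \cite[Thm.1]{Mor21b}.
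Moraga proposed that large groups of this kind should be accounted for by torus actions.
He proved that a Fano type surface with an automorphism of large finite order acquires a torus action on a crepant birational model \cite{Mor21a}.
He also proved that a singularity whose regional fundamental group contains $(\ZZ/m)^n$, with $m$ large, degenerates to a cone over a finite quotient of a crepant birationally toric variety \cite[Thm.1]{Mor20}.
The case of smaller rank is left open in \cite[Rem.1]{Mor20}.
In that generality, tori have been found in the formal neighbourhood of a generic point of a stratum of a blow-up \cite[Thm.1]{Mor21b}, and on the base of a fibration \cite[Thm.8.4]{Mor26}.

The following theorem produces, for every rank, a torus acting on a klt degeneration of the whole singularity.
We shall deduce it from Theorem \ref{torsion}, which is proved afterwards and independently.

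\begin{thm}[existence of torus degenerations]\label{main}
For every $n$ there is an integer $N$ with the following property.
Let $G$ be a finite group acting faithfully on a klt singularity $(X,x)$ of dimension $n$.
\begin{asparaenum}[a.]
\item\label{ab} If $G$ is abelian, then $[G:G\cap T_r]\le N$ for every maximal $G$-equivariant degeneration $X_r$.
\item\label{gen} In general, there are an abelian subgroup $A\subseteq G$ of index at most $N$ and an $A$-equivariant degeneration $X_r$ with $A\subseteq T_r$.
\end{asparaenum}
\end{thm}

\begin{proof}
By the Jordan property recalled above, Part \ref{gen} follows from Part \ref{ab}, and in Part \ref{ab} it suffices to bound the exponent of $G/(G\cap T_r)$.

From now on write $X=\Spec R$ for $X_r$, $\mm$ for the ideal of its vertex, and $T$ for $T_r$.
The group $H=G\cdot T\subseteq\Aut(X)$ is diagonalizable, and $H/T=G/(G\cap T)$.
Decompose $R=\bigoplus R_\chi$ under $H$.
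As the action is faithful, every character of $H$ is the weight of a semi-invariant in the fraction field $K$ of $R$.
Put $K_0=K^H$.
The extension $K^T/K_0$ is Galois with group $H/T$.
If $r=n$ then $K^T=\CC$ and $H=T$, so we assume $r<n$.

We first compare log discrepancies on $K$ and on $K_0$.
For a non-zero rational $m$-canonical form $\theta$ and a divisorial valuation $v$, put $a(v,\theta)=1+\ord_v(\theta)/m$.
This is the log discrepancy of $v$ for the sub-boundary $-\ddiv(\theta)/m$ on any normal model.
Choose $H$-semi-invariants $t_1,\dots,t_r\in K$ whose weights restrict to a basis of the characters of $T$, so that $K=K^T(t_1,\dots,t_r)$.
Then
\[
\eta\mapsto\eta^\sharp=\eta\wedge(d\log t_1\wedge\dots\wedge d\log t_r)^{\otimes m}
\]
is a bijection from the $m$-canonical forms of $K_0$ to the $H$-invariant $m$-canonical forms of $K$.
If $v$ is a $T$-invariant divisorial valuation of $K$, then
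\begin{equation}\label{quot}
a(v,\eta^\sharp)=
\begin{cases}
e\cdot a(u,\eta)&\text{if $v|_{K_0}=e\cdot u$ with $u$ divisorial and $e>0$,}\\
0&\text{if $v|_{K_0}$ is trivial.}
\end{cases}
\end{equation}
Indeed, $v$ is monomial in the $t_i$ over its restriction to $K^T$.
Hence it is toroidal on the product of a model of $K^T$ with a toric variety, which gives \eqref{quot} with $K^T$ in place of $K_0$.
In the finite extension $K^T/K_0$, log discrepancies are multiplied by the ramification index.

Choose $m>0$ with $mK_X$ Cartier.
By the graded Nakayama lemma, $\OO_X(mK_X)$ has a semi-invariant generator $\omega$, say of weight $\chi_0$.
For a semi-invariant $h\in K^*$ of weight $j\chi_0$ with $j>0$, define $\eta_h$ by $\eta_h^\sharp=\omega^j/h$.
For $v$ with a centre on $X$ we have
\begin{equation}\label{disc}
a(v,\eta_h^\sharp)=a_X(v)-\frac{v(h)}{mj}.
\end{equation}
Let $\xi$ be a primitive cocharacter of $T$ which is non-negative on all weights of $R$.
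Its weight valuation $v_\xi$ has a centre on $X$ and is trivial on $K_0$.
So \eqref{quot} and \eqref{disc} give $\langle\xi,\chi_0\rangle=m\,a_X(v_\xi)>0$.
Thus $\chi_0$ is interior to the weight cone, and for each character $\chi$ some $j\chi_0-\chi$ with $j>0$ is a weight of $R$.
The ring $S=\bigoplus_{j\ge0}R_{j\chi_0}$ of invariants of $\ker\chi_0$ is normal and finitely generated.
By the above, $Y=\Proj S$ has function field $K_0$.

We next put a boundary on $Y$.
Since $X\to\Spec S$ is surjective, for each prime divisor $P$ of $Y$ we can choose a prime divisor $Q$ of $X$ dominating the cone over $P$.
It is $T$-invariant, and $\ord_Q|_{K_0}=e_P\ord_P$ for an integer $e_P\ge1$.
Put $\Delta=\sum_P(1-1/e_P)P$.
For sufficiently divisible $j$, a non-zero $h\in S_j$ is a section of the very ample sheaf $\OO_Y(j)$.
Its zero divisor $D_h$ has coefficient $\ord_Q(h)/e_P$ at $P$, as one sees on dividing $h$ by an element of $S_j$ not vanishing on $P$.
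Applying \eqref{quot} and \eqref{disc} to $v=\ord_Q$, we obtain
\begin{equation}\label{bdry}
-\frac1{mj}\ddiv(\eta_h)=\Delta+\frac1{mj}D_h.
\end{equation}
Hence $\Delta$ is a finite sum and $-(K_Y+\Delta)$ is ample.
Moreover, every effective $D\sim_\QQ-(K_Y+\Delta)$ has the form $D_h/(mj)$.

We claim that $(Y,\Delta+D)$ is lc for all such $D$.
Otherwise \eqref{bdry} gives a divisorial valuation $u$ of $K_0$ with $a(u,\eta_h)<0$.
Extend $u$ to $K^T$, and then monomially in the $t_i$ to $K$.
Add to the values of the $t_i$ a large multiple of their degrees in the positive grading.
After normalization we obtain a $T$-invariant divisorial valuation $v$ centred at the vertex, with $a_X(v)<v(h)/(mj)$ by \eqref{quot} and \eqref{disc}.
For $\ell\ge v(h)$, the $H$-invariant $\mm$-primary ideal $\mathfrak a=(h)+\mm^\ell$ therefore has lc threshold less than $1/(mj)$.

By \cite[Lem.4.8]{Zhu21}, the lc threshold of an $\mm$-primary ideal invariant under an algebraic group is computed by an invariant Koll\'ar component.
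Let $v'$ be one for $\mathfrak a$ and $H$.
Then $a_X(v')<v'(\mathfrak a)/(mj)\le v'(h)/(mj)$, that is, $a(v',\eta_h^\sharp)<0$.
By \eqref{quot}, $v'$ is non-trivial on $K_0$.
So $v'$ prolongs the degeneration, contrary to maximality.
This proves the claim.
As $D$ can be chosen to contain the centre of any given divisorial valuation, it also follows that $(Y,\Delta)$ is klt.

Thus $(Y,\Delta)$ satisfies the hypotheses of Theorem \ref{torsion}.
Let $\psi$ be a character of $H/T$ of order $\nu$, and let $f\in K^*$ have weight $\psi$.
Then $f^\nu\in K_0$, and the $\QQ$-divisor $E=\ddiv(f^\nu)/\nu\sim_\QQ0$ on $Y$ has coefficient $\ord_Q(f)/e_P\in\frac1{e_P}\ZZ$ at $P$.
By Theorem \ref{torsion}, $N_0E=\ddiv(g)$ for some $g\in K_0$, where $N_0$ depends only on $n$.
Then $f^{N_0}/g$ is constant, so $\psi^{N_0}=1$.
\end{proof}

\begin{rmk}\
\begin{asparaenum}
\item In dimension three, degeneration cannot be replaced by birational modification, in contrast with the case of surfaces in \cite{Mor21a}.
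For $m=2l+1\ge5$, the quasi-smooth hypersurface
\[
x_0y_0^2+x_1y_1^2+x_0^m+x_1^m+x_2^m=0\quad\text{in }\PP(1,1,1,l,l)
\]
is a klt Fano threefold.
The group $(\ZZ/m)^2$ acts on it by $(x_i,y_i)\mapsto(\zeta_ix_i,\zeta_i^ly_i)$ for $i=0,1$.
It is birational to a standard conic bundle over $\PP^2$ with nodal discriminant of degree $m+2\ge6$, hence irrational \cite[Thm.4.9]{Bea77}.
But a rationally connected threefold with a non-trivial torus action is birationally ruled over a rational surface, hence rational.
So no birational model has a torus action.
On the other hand, the initial form $x_0y_0^2+x_1y_1^2+x_2^m$ is invariant under a two-dimensional torus containing the group.
\item Our proof gives no explicit value for $N$.
\end{asparaenum}
\end{rmk}

A klt pair $(Y,\Delta)$ with $-(K_Y+\Delta)$ ample is \emph{weakly exceptional} if $(Y,\Delta+D)$ is lc for all effective $D\sim_\QQ-(K_Y+\Delta)$, that is, if its $\alpha$-invariant is at least $1$.
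Suppose the coefficients of $\Delta$ have the form $1-1/e$.
With klt in place of lc, such pairs are bounded in each dimension \cite[Thm.1.11]{Bir19}.
Weakly exceptional pairs are not, as $\PP^1$ with orbifold points of orders $2,2,e$ shows.
We shall fibre them until the base has a bounded birational model, and apply induction to the generic fibre.

This requires working over a finitely generated extension $k$ of $\CC$.
Note that $\bar k\cong\CC$ as abstract fields.
A $k$-variety will be normal, projective and geometrically integral, and conditions on singularities are tested over $\bar k$.
It is of Fano type if it carries a klt pair with ample anti-log canonical divisor.
A generalized pair $(Z,B+M)$ in the sense of \cite{BZ16} is \emph{Calabi--Yau of type $(n,I,q)$} if
\begin{compactitem}
\item $Z$ is of Fano type and $\dim Z\le n$,
\item the pair is generalized lc and $K_Z+B+M\sim_\QQ0$,
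\item the coefficients of $B$ lie in the DCC set $I\subseteq[0,1]\cap\QQ$, where $0,1\in I$, and
\item $qM$ is the push-forward of a given nef Cartier divisor on a resolution.
\end{compactitem}
We write $a(v)$ for its log discrepancies and call $v$ an lc place if $a(v)=0$.
Extracting lc places and performing birational contractions changes neither the type nor the function $a$.

We use the following consequences of \cite{BCHM10}; see \cite[\S2]{Bir19}.
They hold over $k$, because a $k$-variety is the generic fibre of a projective morphism of complex varieties and boundaries can be averaged over the Galois group.
\begin{asparaenum}[(F1)]
\item Fano type passes to images under contractions and birational contractions, and to generic fibres of contractions.
\item On a $\QQ$-factorial variety of Fano type one can run an MMP for any divisor $D$.
If $D$ is effective, it contracts only components of $D$ and ends with $D$ semiample.
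If $D$ is not pseudo-effective, it ends with a Mori fibre space.
\item Suppose that a variety of Fano type carries, over $\bar k$, a generalized lc Calabi--Yau pair.
Then any finite set of exceptional divisors with $a<1$ is the set of exceptional divisors of a birational morphism from a $\QQ$-factorial variety of Fano type.
\end{asparaenum}
We also use the two ACC theorems of \cite[Thm.1.5, 1.6]{BZ16}.
Consider generalized lc pairs of bounded dimension, with $q$ fixed and coefficients in a fixed DCC set.
Then the lc thresholds of divisors with coefficients in a fixed DCC set satisfy the ACC.
If in addition $K_Z+B+M\equiv0$, the coefficients of $B$ lie in a finite set (global ACC).
The first lemma is a variant of \cite[Lem.2.48, Prop.2.50]{Bir19}.

\begin{lem}\label{gap}
There is a rational number $c=c(n,I,q)\in(0,\frac12)$ such that every Calabi--Yau pair $(Z,B+M)$ of type $(n,I,q)$ over $\CC$ has the following properties.
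\begin{asparaenum}[a.]
\item\label{gapa} No log discrepancy lies in the interval $(0,c)$.
\item\label{gapb} If $\Theta\ge(1-c)B$, and $(Z,\Theta+M)$ is generalized lc with $K_Z+\Theta+M\sim_\QQ0$, then every lc place of $(Z,\Theta+M)$ is an lc place of $(Z,B+M)$.
\end{asparaenum}
\end{lem}

\begin{proof}
If Part \ref{gapa} fails, there are pairs with log discrepancies $a_i$ strictly decreasing to $0$.
Extract the corresponding divisors by (F3).
The resulting pairs have coefficients in the DCC set $I\cup\{1-a_i\}_i$, contradicting the global ACC.

Suppose that Part \ref{gapb} fails for a sequence of values of $c$ tending to $0$.
In each counterexample let $W$ be an lc place of $\Theta+M$ with log discrepancy $a>0$ for $B+M$.
By (F3) we may pass to a $\QQ$-factorial model $Z'$ of Fano type which contains $W$ and has no other exceptional divisor.
Let $B'$ be the strict transform of $B$ with $W$ removed, and let $\Theta'$ be the crepant pull-back of $\Theta$.
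Then
\[
K_{Z'}+B'+W+M\sim_\QQ aW,\qquad\Theta'\ge(1-c)B'+W.
\]
Run an MMP for $-W$.
It does not contract $W$ and ends with a Mori fibre space on which $W$ is relatively ample.
We keep the notation on this model.
The pair $(Z',\Theta'+M)$ stays generalized lc, hence so is $(Z',(1-c)B'+W+M)$.
By the ACC for thresholds, $(Z',B'+W+M)$ is generalized lc once $c$ is small.

On a general fibre $F$, the divisor $K_{Z'}+tB'+W+M$ is ample for $t=1$ and anti-nef for $t=1-c$.
The relative Picard number is $1$, so $B'|_F\ne0$, and the divisor is numerically trivial on $F$ for some $t\in[1-c,1)$.
Choose a non-zero coefficient $b\in I$ of $B'|_F$.
Along a subsequence, $t$ strictly increases and $b$ does not decrease.
The coefficients of the pairs $(F,(tB'+W+M)|_F)$ then lie in a DCC set and take infinitely many values $tb$.
This contradicts the global ACC.
\end{proof}

For a $k$-variety $Z$ put $V(Z)=(k(Z)^*/k^*)\otimes\QQ$, written additively.
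We call $y\in V(Z)$ \emph{integral} if it lies in the lattice $k(Z)^*/k^*$.
This is a birational notion, and it means that $\ddiv(y)$ is a principal divisor.
Log discrepancies over $k$ are those of the extensions of a valuation to $\bar k(Z)$.

\begin{lem}\label{prim}
Let $Z$ be a $k$-variety of dimension $d>0$ such that $Z_{\bar k}$ carries a Calabi--Yau pair $(Z_{\bar k},B+M)$ of type $(n,I,q)$ with Galois invariant log discrepancies.
Let $U\subseteq Z$ be a non-empty affine open set such that
\begin{equation}\label{neg}
w(f)<0\quad\text{for all lc places $w$ and all $f\in\OO(U)\setminus k$.}
\end{equation}
Let $y\in V(Z)$ satisfy $\ord_P(y)\in\ZZ$ for each prime divisor $P$ of $Z$ that is not an lc place.
Then $Ny$ is integral for some $N>0$ depending only on $(n,I,q)$.
\end{lem}

\begin{proof}
Let $c$ be as in Lemma \ref{gap}, and assume first that lc places exist.

Each lc place $w$ defines a compactification of $U$, as follows.
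By \eqref{neg}, $w$ is not a divisor of $U$.
By (F3), make $w$ a divisor on a $\QQ$-factorial model.
Let $D$ be the sum of the prime divisors on this model other than $w$ and those of $U$.
By \eqref{neg}, the multiples of $D$ have only constant sections.
So the MMP for $D$ contracts exactly the components of $D$.
On the resulting model, the complement of $w$ has the ring of functions $\OO(U)$, so $w$ is big.
Let $Z_w$ be its ample model and $W$ the image of $w$.
Then $W$ is an ample prime divisor, $Z_w\setminus W=U$, and
\begin{equation}\label{sec}
H^0(Z_w,jW)=\{f\in\OO(U)\mid w(f)\ge-j\}.
\end{equation}
We denote the induced Calabi--Yau pair on $Z_{w,\bar k}$ again by $B+M$, and put $\vol(w)=W^d$.

We show that $\vol(w)$ is bounded as $w$ varies.
Fix a smooth closed point $z\in U$, of degree $\delta$ over $k$, and put $a_0=a(\ord_z)$.
Suppose that $\vol(w)>\delta\,(a_0/c)^d$.
Counting dimensions, for large $j$ we find a non-zero $f\in H^0(Z_w,jW)$ with $\ord_z(f)>ja_0/c$.
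For $0\le\lambda\le c/j$ we have
\[
\Theta_\lambda:=B+\lambda\ddiv(f)\ge B-cW\ge(1-c)B,
\]
and $\Theta_\lambda+M$ is not generalized lc for $\lambda=c/j$.
Let $\lambda_0$ be the largest value for which it is.
A log resolution shows that $\Theta_{\lambda_0}+M$ has an lc place $v$ with $v(f)>0$.
By Lemma \ref{gap}.\ref{gapb}, $v$ is an lc place of $B+M$.
This contradicts \eqref{neg}.

We may therefore choose $w$ such that $2\vol(w)>\vol(v)$ for all lc places $v$.
Let $v(W)\ge0$ denote the coefficient of a divisor $v$ in the pull-back of $W$.
If $v$ is an lc place with $v(W)\le\frac12$, then $v(f)\ge-j/2$ for all $f\in H^0(Z_w,jW)$.
By \eqref{sec} for $v$, this gives $\vol(v)\ge2^d\vol(w)$, a contradiction.
So $v(W)>\frac12$ for all lc places.
The log discrepancies of $(B-W)+M$ are the numbers $a(v)+v(W)$.
By Lemma \ref{gap}.\ref{gapa}, they are all at least $c$.

On a resolution, the sum of the nef part and the pull-back of $\frac12W$ is nef and big.
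Replacing it by a general effective divisor with small coefficients, we obtain a boundary $\Gamma$ on $Z_{w,\bar k}$ with log discrepancies at least $c/2$ and $K_{Z_w}+\Gamma\sim_\QQ-\frac12W$.
Put $Z'=Z_w$.

If there are no lc places, let $Z'$ be the anticanonical model of $Z$ and put $W=\Gamma=0$.
Its log discrepancies are at least those of $B+M$, hence at least $c$.

In both cases $(Z'_{\bar k},\Gamma)$ is $c/2$-lc with $-(K_{Z'}+\Gamma)$ ample.
By \cite[Thm.1.1]{Bir21}, the varieties $Z'_{\bar k}$ form a bounded family.
Since $-K_{Z'}-W\sim_\QQ(B-W)+M$ is pseudo-effective, the degree of $W$ is bounded as well.
In particular, the number $b$ of components of $W_{\bar k}$ is bounded.

Put $U'=Z'\setminus W$.
Identifying $\bar k$ with $\CC$, the smooth loci $U^\circ$ of the $U'_{\bar k}$ have finitely many homeomorphism types \cite[Cor.5.1]{Ver76}.
By the Kummer sequence, the torsion subgroup of $\Cl(U'_{\bar k})$ is a quotient of $\Hom(H_1(U^\circ,\ZZ),\QQ/\ZZ)$.
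It is finite, since a variety of Fano type has finitely generated class group.
So its order is at most that of the torsion of $H_1(U^\circ,\ZZ)$, and hence divides some $N_1=N_1(n,I,q)$.

The prime divisors of $U'$ are divisors of $Z$ and are not lc places.
Thus $\ddiv(y)|_{U'}$ is an integral divisor whose class is torsion.
Hence there is an $\bar f\in\bar k(Z)$ such that $\ddiv(\bar f)-N_1\ddiv(y)$ is supported on $W_{\bar k}$.
The Galois group permutes the components of $W_{\bar k}$ through a group $\Pi$ of order dividing $b!$.
The sum of the $\Pi$-conjugates of $\ddiv(\bar f)$ is principal and Galois invariant.
By Hilbert's Theorem 90, it equals $\ddiv(f)$ for some $f\in k(Z)$.
Now $\ddiv(f)-|\Pi|N_1\ddiv(y)$ is $\QQ$-linearly trivial and a multiple of $W$, so it vanishes.
Thus $b!\,N_1y$ is integral.
\end{proof}

\begin{lem}\label{ind}
Let $Y$ be a $k$-variety of Fano type and of dimension at most $n$.
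Let $(Y,B)$ be an lc pair with $K_Y+B\sim_\QQ0$ and $pB$ integral.
Let $U\subseteq Y$ be an open set such that $R=\OO(U)$ has transcendence degree $\dim Y$ over $k$ and
\begin{equation}\label{nonpos}
v(f)\le0\quad\text{for all lc places $v$ and all $f\in R\setminus\{0\}$.}
\end{equation}
Let $y\in V(Y)$ satisfy $\ord_P(y)\in\ZZ$ for each prime divisor $P$ of $Y$ outside $\lfloor B\rfloor$.
Then $Ny$ is integral for some $N>0$ depending only on $n$ and $p$.
\end{lem}

\begin{proof}
We use induction on $n$, for all $k$ simultaneously.
There is nothing to prove if $\dim Y=0$.
No lc place is a divisor of $U$, since by \eqref{nonpos} it would be trivial on $R$, hence on $k(Y)$.

For a finite set $\Sigma$ of lc places put
\[
R_\Sigma=\{f\in R\mid v(f)\ge0\text{ for all }v\in\Sigma\}.
\]
Among the sets $\Sigma$ with $R_\Sigma\ne k$, which include the empty set, choose one for which the transcendence degree $d$ of $R_\Sigma$ is minimal.
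As $k$ is algebraically closed in $k(Y)$, we have $d>0$.

By (F3), pass to a $\QQ$-factorial model containing the members of $\Sigma$ as divisors.
Let $D$ be the sum of its prime divisors which neither lie in $\Sigma$ nor are divisors of $U$.
Run an MMP for $D$, and replace $(Y,B)$ by the resulting crepant model and $U$ by the complement of $D$ and $\Sigma$.
Only lc places have been extracted, and only components of $D$ have been contracted.
So $R$ is unchanged and all hypotheses persist.
Now there is a contraction $g\colon Y\to Z$ with $D=g^*L$ for an effective ample $\QQ$-divisor $L$.
The open set $U_Z=Z\setminus\Supp L$ is affine with $\OO(U_Z)=R_\Sigma$, and $\dim Z=d$.

Let $F$ be the generic fibre of $g$.
It is a variety of Fano type over $k(Z)$, of dimension less than $n$.
The ring $\OO(U\cap F)$ is the localization of $R$ at $R_\Sigma\setminus\{0\}$.
The lc places of $(F,B|_F)$ are those of $(Y,B)$ which are trivial on $k(Z)$.
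So the hypotheses hold on $F$.
By induction there is an $N_1=N_1(n,p)$ such that
\[
N_1y=f+z\quad\text{with $f\in V(Y)$ integral and $z\in V(Z)$.}
\]
In particular $\ord_P(z)\in\ZZ$ for all prime divisors $P$ of $Y$ outside $\lfloor B\rfloor$.

We shall apply Lemma \ref{prim} to a multiple of $z$.
By the canonical bundle formula for Fano type fibrations \cite[Prop.6.3]{Bir19}, the discriminant and moduli parts of $g$ form a Calabi--Yau pair on $Z_{\bar k}$ of type $(n,I,q)$, where $I$ and $q$ depend only on $n$ and $p$.
If $g$ is birational, this pair is the push-forward of $B$.
By the definition of the discriminant, its log discrepancies are
\begin{equation}\label{cbf}
a(w)=\min\{a(v)/e\mid v|_{k(Z)}=e\cdot w,\ e>0\},
\end{equation}
where $v$ runs over divisorial valuations and $a(v)$ refers to $(Y,B)$.
They are Galois invariant.

Let $w$ be an lc place on $Z$.
By \eqref{cbf}, a multiple of $w$ is the restriction of an lc place $v$ of $(Y,B)$.
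By \eqref{nonpos}, $w$ is non-positive on $R_\Sigma\setminus\{0\}$ and takes the value $0$ on $R_{\Sigma\cup\{v\}}\setminus\{0\}$.
Since $w$ is non-trivial on $k(Z)$, the ring $R_{\Sigma\cup\{v\}}$ has transcendence degree less than $d$.
By minimality it equals $k$.
This proves \eqref{neg} for $U_Z$.

Finally, let $Q$ be a prime divisor of $Z$ which is not an lc place.
Let $P$ be a prime divisor of $Y$ dominating $Q$, with multiplicity $e$.
By Lemma \ref{gap}.\ref{gapa} and \eqref{cbf},
\[
c\le a(Q)\le a(P)/e\le1/e.
\]
So $P$ is outside $\lfloor B\rfloor$, whence $e\ord_Q(z)\in\ZZ$, and $e\le1/c$.
Thus Lemma \ref{prim} applies to $\lfloor1/c\rfloor!\,z$.
A bounded multiple of $z$, and hence of $y$, is integral.
\end{proof}

\begin{thm}[bounded torsion for weakly exceptional pairs]\label{torsion}
For every $n$ there is an integer $N>0$ with the following property.
Let $(Y,\Delta)$ be a complex weakly exceptional pair of dimension at most $n$, with $\Delta=\sum_P(1-1/e_P)P$ for positive integers $e_P$.
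Let $E\sim_\QQ0$ be a $\QQ$-divisor whose coefficient at each prime divisor $P$ lies in $\frac1{e_P}\ZZ$.
Then $NE$ is principal.
\end{thm}

\begin{proof}
By the boundedness of complements \cite[Thm.1.7]{Bir19}, there is a boundary $B\ge\Delta$ with $(Y,B)$ lc and $p(K_Y+B)\sim0$, where $p$ depends only on $n$.
The divisor $L=B-\Delta\sim_\QQ-(K_Y+\Delta)$ is effective and ample, so $U=Y\setminus\Supp L$ is affine.
For non-zero $f\in\OO(U)$ and small rational $\lambda>0$, the divisor $L+\lambda\ddiv(f)$ is effective.
By weak exceptionality, $(Y,B+\lambda\ddiv(f))$ is lc, which gives \eqref{nonpos}.

If $P$ is outside $\lfloor B\rfloor$, then $1-1/e_P\le1-1/p$, so $e_P\le p$.
Thus $p!\,E=\ddiv(y)$ for some $y\in V(Y)$ satisfying the hypothesis of Lemma \ref{ind}.
\end{proof}

\begin{cor}[large class groups and fundamental groups]
For every $n$ there is an $N$ such that the following holds for all klt singularities $(X,x)$ of dimension $n$ and all $m>N$.
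\begin{asparaenum}[a.]
\item If $\Cl(\OO_{X,x})$ contains $(\ZZ/m)^s$, then $(X,x)$ has a degeneration of rank at least $s$.
\item If the regional fundamental group contains $(\ZZ/m)^s$, then a quasi-\'etale cover of degree at most $N$ of an \'etale neighbourhood of $x$ has a degeneration of rank at least $s$.
\end{asparaenum}
For $s=n$ these degenerations are toric.
\end{cor}

\begin{proof}
Let $\tilde X$ be the abelian cover defined by the given subgroup of the class group in the first case, and the universal quasi-\'etale cover in the second.
It is a klt singularity.
Theorem \ref{main} gives an abelian group $A$ of deck transformations and an $A$-equivariant degeneration $\tilde X_r$.
Here $A$ is the full group in the first case and has index at most $N$ in the second.
The torus $T_r$ meets $(\ZZ/m)^s$ in a subgroup of index at most $N$.
This subgroup has order at most $m^r$, so $m^s\le Nm^r$ and $s\le r$.

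It remains to descend the degeneration to $\tilde X/A$.
At each step, $A$ acts freely in codimension one.
Indeed, the flat family is smooth along the smooth locus of its special fibre, and so are the fixed loci there; hence a fixed divisor in the special fibre would deform to the other fibres.
Invariant Koll\'ar components therefore descend to the quotients \cite[Lem.2.13]{LX20}.
Taking $A$-invariants commutes with passing to graded rings, up to rescaling degrees.
So $\tilde X_r/A$ is a degeneration of rank $r$ of $\tilde X/A$.
\end{proof}

\begin{cor}[finite groups acting on Fano varieties]
For every $n$ there is an $N$ such that the following holds for every klt Fano variety $F$ of dimension $n$ and every finite group $G\subseteq\Aut(F)$.
\begin{asparaenum}[a.]
\item For some abelian subgroup $A\subseteq G$ of index at most $N$, a chain of $A$-equivariant flat degenerations leads from $F$ to a klt Fano variety on which $A$ acts faithfully as a subgroup of a torus.
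\item If the $\alpha$-invariant of $F$ is at least $1$, then $|G|\le N$.
\end{asparaenum}
\end{cor}

\begin{proof}
Let $X$ be the cone over $F$ for a very ample multiple of $-K_F$.
It is klt and $G$ acts on it.
So $G$ has an abelian subgroup $A$ with $n+1$ generators and of index at most $J(n+1)$.

The Koll\'ar component $F$ gives the degeneration $X_1=X$.
Prolong it to a maximal $A$-equivariant degeneration $X_r$.
By Theorem \ref{main}.\ref{ab}, we may shrink $A$ by a bounded index so that $A\subseteq T_r$.
Taking $\Proj$ for the first grading gives a chain of flat degenerations from $F$ to a variety $F'$, on which $A$ acts through $T_r/T_1$.
The graded pieces are unchanged as $A$-modules, so this action is faithful.

Now $X_r$ is the cone over $F'$ for an ample $\QQ$-divisor $\Lambda$.
As it is klt, $(F',\Delta')$ is a klt log Fano pair for a boundary $\Delta'$ supported on the fractional part $\{\Lambda\}$ \cite[Prop.42]{Kol04}.
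The Hilbert function
\[
h^0(F',\lfloor j\Lambda\rfloor)=\frac{\Lambda^n}{n!}j^n-\frac{(\frac12K_{F'}+\{j\Lambda\})\cdot\Lambda^{n-1}}{(n-1)!}j^{n-1}+O(j^{n-2})
\]
equals that of $F$, which is a polynomial for large $j$.
Hence $\Lambda$ is integral and $\Delta'=0$.
This proves the first part.

In the second part, $F/A$ with its branch divisor is weakly exceptional.
As at the end of the proof of Theorem \ref{main}, Theorem \ref{torsion} bounds the order of each character of $A$.
This bounds $|A|$ and hence $|G|$.
\end{proof}

\end{document}
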